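\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\LL}{\mathcal{L}}
\newcommand{\LQ}{\mathcal{L}(Q_1)}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\rest}{{\restriction}}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Col}{Col}

\title{Weak Beth definability for $\LQ$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

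\begin{abstract}
We prove in ZFC that $\LQ$, first order logic with the quantifier ``there are uncountably many'', has the \textit{weak Beth property}: if a sentence specifies exactly one relation in every structure, then a formula defines that relation. The question goes back to Friedman, and Mekler and Shelah showed in 1985 that a positive answer is consistent. On the way we prove that every consistent countable $\LQ$-theory has a model whose automorphism group has only countably many orbits on finite tuples. The automorphisms come from limits along partitions into countably many pieces, ordered by refinement, a device reminiscent of Cartagena logic.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\subsection*{Implicit definitions and the quantifier ``uncountably many''}

In first order logic, a relation that is determined by a set of axioms can be defined by a formula. This is Beth's Definability Theorem (Beth \cite{beth}). The word ``determined'' has two readings. We may ask that every structure carry \textit{at most one} relation satisfying the axioms, or that every structure carry \textit{exactly one}. A logic has the \textit{Beth property} if the first hypothesis always yields an explicit definition, and the \textit{weak Beth property} if the second one does.

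The natural first test beyond first order logic is $\LQ$, which adds the quantifier ``there are uncountably many''. It is countably compact and has a simple complete axiomatization (Keisler \cite{keisler}). In 1973, Friedman \cite{friedman} proved that it fails the Beth property, and drew attention to the weak version. In 1985, Mekler and Shelah \cite{ms} proved it consistent with ZFC that $\LQ$ has the weak Beth property. Whether ZFC alone proves this was left open, and the question is stated as an open problem in V\"a\"an\"anen's recent survey \cite{vaananen}.

Set theory enters through the hypothesis. That a relation is unique, or that a given formula defines it, is a matter of provability in Keisler's calculus, and forcing cannot change it. That \textit{every structure has a relation} of a certain kind is a different sort of statement. Martin's Axiom has many consequences of this form which ZFC does not prove. It was therefore conceivable that such an axiom would supply a solution to some implicit definition in every structure, with no formula defining it.

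We show that this never happens: \textit{$\LQ$ has the weak Beth property, provably in ZFC} (Theorem \ref{main}). The implicit definition may be a countable theory, and solutions need only be assumed to exist in structures of size at most $\aleph_1$.

One of our tools resembles an idea from the Cartagena logic of Kivim\"aki, V\"a\"an\"anen and Villaveces \cite{kvv}. There, an uncountable tuple is handled only after it has been partitioned into countably many pieces. The assertions made about a partition are those that survive refinement, so that separate demands can always be met together on a common refinement. We use countable partitions of the set of all finite tuples of countable ordinals. For a single countable partition, any tuple can be moved, at suitable places, without changing the pieces its subtuples lie in. By passing to the limit along finer and finer partitions, we obtain canonical ways of moving tuples that preserve \textit{all} relations on $\omega_1$. No theorem about Cartagena logic itself is needed.

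The proof has four steps.
\begin{itemize}
\item Limits along partitions equip the ultrafilters on the finite powers of $\omega_1$ with a structure that we call a \textit{cut system} (Theorem \ref{cutsexist}).
\item A countable cut system yields a model in which any two tuples of the same type are conjugate under an automorphism (Theorem \ref{homogeneous}).
\item In such a model a unique solution is a union of countably many types, so it is coded by a real. From this we deduce that if solutions always exist, then they continue to exist in all forcing extensions (Theorem \ref{persistence}).
\item We may thus ask for the solution in a generic model, where the symmetry of the forcing makes it definable.
\end{itemize}
The first three steps are the new part. The last one is in the spirit of the consistency result of \cite{ms}, and we prove it in the form we need.

Several other ingredients have a history. Homogeneous models were connected with definability by Shelah \cite{sh199}, who constructed them for cofinality logic in \cite{sh750}. Models of $\LQ$-theories with many automorphisms were built by Ebbinghaus \cite{ebbinghaus}. Adding a model by forcing and then removing the forcing by Keisler's theorem is a method used in Shelah \cite{sh73}. Lemma \ref{extension} is a version of Keisler's main lemma in \cite{keisler}, and Lemma \ref{descent} is a relative of Svenonius' theorem \cite{svenonius}.

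\subsection*{Plan of the paper and conventions}

Section \ref{secttypes} explains how truth in $\LQ$ can be computed from types. Section \ref{sectcuts} defines and constructs cut systems, Section \ref{secthom} builds the homogeneous models, and Section \ref{sectbeth} proves the definability theorem. General background can be found in \cite{bf}. For forcing, the $\Delta$-system lemma and the weak homogeneity of the collapse $\Col(\omega,\lambda)$, see \cite{jech}.

We write $Q$ for $Q_1$ inside formulas. Signatures are relational. This costs nothing, since the main theorem allows a background theory, which can say that a relation is the graph of a function. Finite sets count as countable. For a finite set $E$, we write $E+y$ for $E\cup\{y\}$, where $y\notin E$. A \textit{tuple} in $N$ is a map $a:E\to N$ with $E$ finite. We use three published results.

\begin{fact}[Keisler, \cite{keisler}]\label{keisler}\leavevmode
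\begin{enumerate}
\item There is a sound, computable, finitary proof system for $\LQ$ such that every countable theory which it does not refute has a model of size $\leq\aleph_1$.
\item There is a sound proof system for $\LL_{\omega_1\omega}(Q_1)$, with countable proofs, such that every sentence which it does not refute has a model of size $\leq\aleph_1$. Proofs remain proofs after forcing. Hence a sentence with a model in a forcing extension has a model of size $\leq\aleph_1$ in the ground model.
\end{enumerate}
\end{fact}

A set of $\LQ$-formulas, of any size, is \textit{consistent} if each finite subset is satisfiable. By Fact \ref{keisler}(1), forcing does not affect consistency.

\begin{fact}[Shoenfield, see \cite{jech}]\label{shoenfield}
A true $\Pi^1_2$ statement with real parameters remains true in every forcing extension.
\end{fact}

\begin{fact}[Ellis--Numakura Lemma, \cite{ellis}]\label{ellis}
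Let a nonempty semigroup carry a compact Hausdorff topology in which $\rho\mapsto\rho\rho'$ is continuous for each $\rho'$. Then it has an idempotent.
\end{fact}

\section{Type systems}\label{secttypes}

If a model realizes only countably many types, then a set is uncountable exactly when uncountably many of its elements share a type. In this section we use that observation to replace models by families of types. We fix a signature $\sigma$.

\subsection{Large and small types}

We treat the elements of any finite set as variables.

\begin{de}
A \textit{type on $F$} is a maximal consistent set of $\LQ$-formulas with free variables in the finite set $F$. Given a map $j:E\to F$, the \textit{pull-back} $j^*p$ of a type $p$ on $F$ consists of the formulas in the variables $E$ that belong to $p$ after each $x$ is replaced by $j(x)$. If $j$ is an inclusion, we write $p\rest E$.
\end{de}

\begin{de}
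A type $q$ on $E+y$ is \textit{small} if there is a formula $\psi$ such that $\psi\wedge\neg Qy\,\psi\in q$. Otherwise it is \textit{large}.

Let $p$ be a type on $F$, let $A\subseteq F$ and let $b\in F$. We call $b$ \textit{small over $A$}, or \textit{large over $A$}, if the pull-back of $p$ along the map $A+y\to F$ that fixes $A$ and sends $y$ to $b$ is small, or large, respectively.
\end{de}

\begin{lem}\label{basic}
Let $p$ be a type on $F$.
\begin{enumerate}
\item If $b$ is small over $A$, it is small over every larger subset of $F$.
\item If $b$ is small over $A$ and $c$ is small over $A\cup\{b\}$, then $c$ is small over $A$.
\item Let $\Gamma$ be a nonempty set of formulas in the variables $F+y$, closed under conjunction. If $\exists y\,\psi\in p$ for all $\psi\in\Gamma$, then some type on $F+y$ contains $p\cup\Gamma$. If $Qy\,\psi\in p$ for all $\psi\in\Gamma$, then some large type does.
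\end{enumerate}
\end{lem}
\begin{proof}
(1) The same formula is a witness.

(2) Let $\psi(A,y)$ and $\chi(A,y,z)$ be the two witnesses. The formula $\exists y(\psi\wedge\chi\wedge\neg Qz\,\chi)$ holds of $c$ according to $p$. Whenever $\neg Qy\,\psi$ holds, it defines a countable union of countable sets.

(3) The first assertion is immediate. For the second, the set
\[
p\cup\Gamma\cup\{\neg\chi:\neg Qy\,\chi\in p\}
\]
is consistent, because finitely many countable sets cannot cover an uncountable one. Each of its completions is large.
\end{proof}

For a map $j:E\to F$, let $j+y:E+y\to F+y$ be the extension that fixes $y$.

\begin{de}\label{typesystem}
Let $T$ be a complete consistent theory, that is, a type on $\emptyset$. A \textit{type system} for $T$ assigns to each finite set $E$ a set $S(E)$ of types on $E$, in such a way that $S(\emptyset)=\{T\}$, the family is closed under pull-backs, and the following hold.
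\begin{enumerate}
\item[(S1)] If $p\in S(E)$ and $\exists y\,\psi\in p$, then some $q\in S(E+y)$ contains $p\cup\{\psi\}$. If $Qy\,\psi\in p$, then $q$ can be taken large.
\item[(S2)] If $j:E\to F$, $p\in S(F)$, $q\in S(E+y)$ and $q\rest E=j^*p$, then some $p^+\in S(F+y)$ satisfies $p^+\rest F=p$ and $(j+y)^*p^+=q$. If $q$ is large, then $p^+$ can be taken large.
\end{enumerate}
The system is \textit{countable} if $\sigma$ and all the sets $S(E)$ are countable.
\end{de}

\begin{rmk}\label{ST}
By Lemma \ref{basic}(3), the types containing $T$ form a type system, which we denote by $S_T$. A type system is determined by the sets $S(m)$ for $m<\omega$. It remains a type system in any forcing extension, although it need not contain the types of that extension. In particular, a collapse makes it a countable type system.
\end{rmk}

\subsection{Full models}

For the rest of the section, $S$ is a countable type system for $T$.

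\begin{de}
A \textit{labelling} of a set $N$ assigns a type $t(a)\in S(E)$ to each tuple $a:E\to N$, so that $t(a\circ j)=j^*t(a)$. An element $b$ \textit{realizes} $q\in S(E+y)$ over $a$ if $t(a,b)=q$.
\begin{enumerate}
\item The labelling is \textit{saturated} if, for every tuple $a$, every $q\in S(E+y)$ extending $t(a)$ is realized over $a$.
\item An \textit{$S$-model} is a set with a saturated labelling in which the label of a pair of distinct elements never contains $x=y$.
\item An $S$-model is \textit{full} if, for every tuple $a$, each large extension of $t(a)$ in $S$ has uncountably many realizations over $a$, and each small one has countably many.
\end{enumerate}
\end{de}

A saturated labelling gives an $S$-model once we identify the elements which it declares equal. In an $S$-model, every type in $S$ is the label of some tuple. We regard an $S$-model as a $\sigma$-structure by reading the atomic formulas off the labels.

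Let $R\notin\sigma$ be an $n$-ary relation symbol. Each set $r\subseteq S(n)$ interprets $R$ in an $S$-model $N$, by
\[
r^N:=\{a\in N^n:t(a)\in r\}.
\]
The next definition computes truth in $(N,r^N)$ without mentioning $N$. It makes sense for uncountable type systems too.

\begin{de}\label{virtual}
For $p\in S(E)$ and a formula $\psi$ of signature $\sigma\cup\{R\}$ in the variables $E$, define $p\models_r\psi$ by recursion, with the usual clauses for the connectives:
\begin{align*}
p\models_r\psi&\iff\psi\in p,\quad\text{for atomic $\psi$ without $R$},\\
p\models_r R(j(0),\dots,j(n-1))&\iff j^*p\in r,\quad\text{for }j:n\to E,\\
p\models_r\exists y\,\psi&\iff q\models_r\psi\text{ for some }q\supseteq p\text{ in }S(E+y),\\
p\models_r Qy\,\psi&\iff q\models_r\psi\text{ for some large }q\supseteq p\text{ in }S(E+y).
\end{align*}
\end{de}

Given $S$ and $r$, this relation is unaffected by forcing.

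\begin{lem}[Truth Lemma]\label{truth}
Let $N$ be a full $S$-model and let $r\subseteq S(n)$. Then
\[
(N,r^N)\models\psi(a)\iff t(a)\models_r\psi.
\]
Moreover, $t(a)$ is the actual $\LQ$-type of $a$ in $N$. In particular, $N\models T$.
\end{lem}
\begin{proof}
The equivalence is proved by induction on $\psi$. Saturation handles $\exists$. For $Q$, recall that $S(E+y)$ is countable. By the induction hypothesis, $\psi(a,y)$ therefore has uncountably many solutions if and only if some $q\models_r\psi$ has uncountably many realizations over $a$. By fullness, these are exactly the large $q$ extending $t(a)$.

For the second assertion, we show by induction that $p\models_r\psi$ is equivalent to $\psi\in p$ when $R$ does not occur in $\psi$. In the quantifier steps one direction is (S1). For the other, if $q\supseteq p$ contains $\psi$, then $\exists y\,\psi\in p$, and if $q$ is also large, then $Qy\,\psi\in p$.
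\end{proof}

\subsection{The generic full model}

For $S$-models $N$ and $N'$, write $N\sqsubseteq N'$ if $N\subseteq N'$, the labellings agree on $N$, and every element of $N'\setminus N$ is large over every finite subset of $N$. This relation is transitive.

\begin{lem}\label{extension}
There is a countable $S$-model. If $N$ is one, $a$ is a tuple in $N$ and $q$ is a large extension of $t(a)$ in $S$, then there is a countable $S$-model $N'\sqsupseteq N$ in which an element outside $N$ realizes $q$ over $a$.
\end{lem}
\begin{proof}
We begin with the second assertion. Take a countably infinite set $Y$ disjoint from $N$, and fix $z\in Y$. We build increasing finite sets $F_k\subseteq N\cup Y$ containing $z$, and increasing types $p_k\in S(F_k)$. Writing $A_k:=F_k\cap N$, we maintain:
\[
\textit{$p_k\rest A_k$ is the label of $A_k$ in $N$, and $z$ is large over $A_k$.}\tag{$*$}
\]
By (S2) we can start with $F_0=\ran(a)+z$ and a type $p_0$ in which $z$ realizes $q$ over $a$. Three kinds of step are available.
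\begin{enumerate}
\item \textit{Adding $c\in N\setminus A_k$.} By (S2), the label of $A_k+c$ and the type $p_k\rest(A_k+z)$ have a common extension in which $z$ is large over $A_k+c$. A second use of (S2), with $c$ as the new variable, amalgamates this extension with $p_k$ over $A_k+z$.
\item \textit{Realizing a type.} Given $j:E\to F_k$ and an extension of $j^*p_k$ in $S(E+y)$, we use (S2) to realize it by a new element of $Y$.
\item \textit{Absorbing an element $b\in F_k$ that is small over $A_k$.} Choose $c\in N$ realizing the type of $b$ over $A_k$. If $c\in A_k$, then $p_k$ already contains $b=c$. Otherwise, pull $p_k$ back along the map $F_k+c\to F_k$ that fixes $F_k$ and sends $c$ to $b$. By Lemma \ref{basic}(2), $z$ is large over $A_k+c$.
\end{enumerate}
Arrange the steps so that all tasks of the first two kinds are carried out, and so that step (3) is attempted infinitely often for each $b$. The result is a saturated labelling of $\bigcup_kF_k$. Let $N'\supseteq N$ be the corresponding $S$-model. An element that is small over a finite subset of $N$ has been identified with an element of $N$, so $N\sqsubseteq N'$. By $(*)$, the element $z$ is new.

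For the first assertion, start from the empty set and use only step (2).
\end{proof}

\begin{de}
The forcing $\PP_S$ consists of the $S$-models whose universe is a countable subset of $\omega_1$. A condition $N'$ is stronger than $N$ if $N\sqsubseteq N'$. For a generic filter $G$, we put $N_G:=\bigcup G$.
\end{de}

\begin{lem}\label{generic}
$N_G$ is a full $S$-model of size $\leq\aleph_1$.
\end{lem}
\begin{proof}
The union of a countable $\sqsubseteq$-chain of conditions is a condition stronger than all of them, so $\PP_S$ preserves $\omega_1$. As a directed union of $S$-models, $N_G$ is an $S$-model. Let $a$ be a tuple in some $N\in G$. All realizations of a small type over $a$ lie in $N$. By Lemma \ref{extension} and density, each large extension of $t(a)$ is realized by arbitrarily large countable ordinals.
\end{proof}

\section{Cut systems}\label{sectcuts}

Our next aim is a full model with many automorphisms. It will be assembled from finite approximations, in $\omega_1$ countable levels. An approximation describes finitely many elements, together with finitely many \textit{cuts}, which mark the boundaries between levels. The cuts will not be elements of the model.

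Two things are needed to combine approximations without damaging the partial automorphisms they contain. First, the part above a cut must be copied below that cut in a \textit{canonical} way, so that tuples of equal type are copied alike. Second, a cut must carry no information about what lies below it. We state these requirements as axioms, and then show that they can be met simultaneously (Theorem \ref{cutsexist}).

\subsection{Definition of a cut system}

A \textit{frame} is a finite set in which each element is designated either as a \textit{point} or as a \textit{cut}. Maps between frames send points to points and cuts to cuts, and need not be injective. In $F+y$ the new element is a point, and in $F+d$ it is a cut.

\begin{de}[Cut system]\label{cutsystem}
Let $S$ be a type system. A \textit{cut system over $S$} has the following data:
\begin{itemize}
\item a set $X(F)$ for each frame $F$, and a map $j^*:X(F)\to X(E)$ for each $j:E\to F$, with $\mathrm{id}^*=\mathrm{id}$ and $(j\circ i)^*=i^*\circ j^*$; on frames without cuts, these are the sets and pull-backs of $S$;
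\item a linear preorder $\leq_p$ on $F$ for each $p\in X(F)$, such that $s\leq_{j^*p}u$ if and only if $j(s)\leq_p j(u)$.
\end{itemize}
We say that $s$ is \textit{below} $d$ if $s<_pd$. The axioms are as follows.
\begin{enumerate}
\item[(X1)] If $j:E\to F$, $p\in X(F)$, $q\in X(E+y)$ and $q\rest E=j^*p$, then some $p^+\in X(F+y)$ satisfies $p^+\rest F=p$ and $(j+y)^*p^+=q$.
\item[(X2)] Every $p\in X(F)$ has exactly one extension in $X(F+d)$ in which all of $F$ is below $d$.
\item[(X3)] In any $p\in X(F)$, if a set $A$ of points is below a cut $d$, then so is every point that is small over $A$.
\item[(X4)] Every large $q\in S(E+y)$ has an extension in $X(E+y+d)$ in which $E$ is below $d$ and $y$ is not.
\end{enumerate}
For the last axiom, let $p\in X(F)$ and let $d\in F$ be a cut. Form the frame $F^d$ by adding to $F$ a new copy $s'$ of each element $s$ that is not below $d$. For $s$ below $d$, put $s':=s$. If $j:E\to F$ sends a cut $c$ to $d$, and $E^c$ is formed using $j^*p$, then $j$ extends to $j^+:E^c\to F^d$ by $j^+(s'):=j(s)'$.
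\begin{enumerate}
\item[(X5)] The system has an operation $(p,d)\mapsto D(p,d)\in X(F^d)$ such that
\begin{enumerate}
\item the pull-backs of $D(p,d)$ along $s\mapsto s$ and $s\mapsto s'$ both equal $p$;
\item in $D(p,d)$, the element $s'$ is below $d$ for every $s\in F$;
\item $(j^+)^*D(p,d)=D(j^*p,c)$, whenever $j$ and $c$ are as above.
\end{enumerate}
\end{enumerate}
The cut system is \textit{countable} if $S$ and all the sets $X(F)$ are countable.
\end{de}

As in Remark \ref{ST}, a cut system remains one in every forcing extension.

\subsection{Limits along countable partitions}

Let $\Omega$ be a structure with universe $\omega_1$ in which every finitary relation on $\omega_1$ is named, and let $T_\Omega$ be its $\LQ$-theory. The types in $S_{T_\Omega}(E)$ are in natural bijection with the ultrafilters on $\omega_1^E$, and we identify the two. The pull-back $j^*p$ becomes the image of $p$ under $x\mapsto x\circ j$. A type $q$ on $E+y$ is small if and only if, for some $h:\omega_1^E\to\omega_1$,
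\[
x(y)<h(x\rest E)\quad\text{for $q$-almost all }x.
\]

\begin{de}
For a frame $F$, let $Z(F)$ be the set of ultrafilters $p$ on $\omega_1^F$ such that
\[
\{x:x(d)\in C\}\in p\quad\text{for every cut $d\in F$ and every club }C\subseteq\omega_1.
\]
Put $s\leq_pu$ if $x(s)\leq x(u)$ for $p$-almost all $x$.
\end{de}

Each $Z(F)$ is a closed subset of the compact space $\beta(\omega_1^F)$ of ultrafilters. The pull-backs $j^*:Z(F)\to Z(E)$ are continuous, and $\leq_p$ is a locally constant function of $p$. Our cut system will be found inside $Z$.

\begin{de}
A \textit{partition} is a function $f:\omega_1^{<\omega}\to\omega$, and its \textit{pieces} are the sets $f^{-1}\{k\}\cap\omega_1^m$. A partition $g$ \textit{refines} $f$ if each piece of $g$ is contained in a piece of $f$. For a finite set $a\subseteq\omega_1$, a map $e:a\to\omega_1$ \textit{respects} $f$ if
\[
f(e\circ x)=f(x)\quad\text{for all }x\in a^m\text{ with }m\leq|a|.
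\]
\end{de}

\begin{notation}\leavevmode
\begin{enumerate}
\item Let $\Omega_f$ be $(\omega_1,<)$ with a predicate for each piece of $f$. Its signature is countable, so the ordinals $\delta<\omega_1$ that are universes of elementary submodels of $\Omega_f$ form a club $C_f$.
\item Any two partitions have a common refinement. We can therefore fix an ultrafilter $\WW$ on the set of partitions that contains $\{g:g\text{ refines }f\}$ for every $f$.
\item Fix an ultrafilter $\DD$ on $[\omega_1]^{<\omega}$ that contains $\{a:\alpha\in a\}$ for every $\alpha<\omega_1$.
\item A triple $(f,x,a)$ is \textit{admissible} for a frame $F$ if $f$ is a partition, $a\in[\omega_1]^{<\omega}$, $x:F\to a$, and $x(d)\in C_f$ for every cut $d\in F$.
\end{enumerate}
\end{notation}

Let $p\in Z(F)$, and let $k$ map the admissible triples into a compact Hausdorff space. We define
\[
\Lim_pk:=\lim_{f\to\WW}\ \lim_{x\to p}\ \lim_{a\to\DD}\ k(f,x,a).
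\]
This makes sense, since for each $f$ the triple is admissible for $p$-almost all $x$ and then for $\DD$-almost all $a$. The operator $\Lim_p$ commutes with continuous maps, and its value lies in any closed set containing the values of $k$. For $j:E\to F$, the definition of $j^*p$ gives
\begin{equation}\label{change}
\Lim_pk(f,x\circ j,a)=\Lim_{j^*p}k(f,x,a).
\end{equation}

The next lemma is where refinement is used (compare \cite{kvv}). A map respecting one partition preserves only countably much information, but in the limit nothing is lost.

\begin{lem}[Refinement Lemma]\label{refinement}
Let $p\in Z(F)$. Suppose that for every admissible triple, $k(f,x,a)$ is an ultrafilter on $\omega_1^F$ containing the set
\[
\{e\circ x:e:a\to\omega_1\text{ respects }f\}.
\]
Then $\Lim_pk=p$.
\end{lem}
\begin{proof}
Enumerate $F$, so that $\omega_1^F$ is identified with $\omega_1^m$, and let $A\subseteq\omega_1^m$. Some partition has $A$ as a union of pieces, and this property passes to refinements. Hence it holds for $\WW$-almost all $f$. For such $f$, and for admissible $(f,x,a)$ with $|a|\geq m$, we have
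\[
A\in k(f,x,a)\iff x\in A.
\]
Taking the three limits, $A\in\Lim_pk$ if and only if $A\in p$.
\end{proof}

\subsection{Duplication}

\begin{lem}\label{duplication}
There is an operation $D_0$ on $Z$ that satisfies \textup{(X5)}.
\end{lem}
\begin{proof}
For a fixed finite $a$, respecting $f$ is a first order condition over $\Omega_f$ on the values of a map $e:a\to\omega_1$, and the identity satisfies it. By elementarity, for each $\delta\in C_f$ we can choose a map
\[
e_{f,\delta,a}:a\to\delta
\]
that respects $f$ and fixes $a\cap\delta$ pointwise.

Let $p\in Z(F)$ and let $d\in F$ be a cut. For an admissible triple $(f,x,a)$, extend $x$ to $x^+:F^d\to\omega_1$ by setting
\begin{equation}\label{copy}
x^+(s'):=e_{f,x(d),a}(x(s))
\end{equation}
for each $s$ not below $d$. View $x^+$ as a principal ultrafilter, and put
\[
D_0(p,d):=\Lim_px^+.
\]
The restriction of $D_0(p,d)$ to $F$ is $p$. For $p$-almost all $x$, equation \eqref{copy} also holds when $s$ is below $d$, since then $x(s)<x(d)$. By Lemma \ref{refinement}, the pull-back along $s\mapsto s'$ is therefore $p$ as well. This proves (a), and shows that $D_0(p,d)\in Z(F^d)$.

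Clause (b) holds because $e_{f,x(d),a}$ takes values below $x(d)$. For (c), note that for fixed $f$ and $a$ the right side of \eqref{copy} depends only on $x(s)$ and $x(d)$. Thus $x^+\circ j^+=(x\circ j)^+$, and \eqref{change} applies.
\end{proof}

\subsection{Normalization}

The family $Z$ does not satisfy the uniqueness in (X2), because an ordinal can be related in many ways to the ordinals below it. We repair this by choosing the cuts afresh, while leaving the type of the points unchanged.

Fix an ultrafilter $\VV$ on $\omega_1$ containing all clubs. For an ultrafilter $p$ on $\omega_1^F$, define the ultrafilter $p\otimes\VV$ on $\omega_1^{F+d}$ by
\[
A\in p\otimes\VV\iff\{x:\{\gamma:(x,\gamma)\in A\}\in\VV\}\in p.
\]
The map $p\mapsto p\otimes\VV$ is continuous and commutes with pull-backs.

\begin{de}
For $p\in Z(F)$ and a cut $d\in F$, let $F_{<d}$ be the set of elements below $d$. We call $p$ \textit{spread} if, for every cut $d\in F$,
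\[
p\rest(F_{<d}+d)=(p\rest F_{<d})\otimes\VV.
\]
\end{de}

By the properties of $\otimes$ just noted, and since $\leq_p$ is locally constant, the spread ultrafilters form a closed subset of $Z(F)$. Their pull-backs are again spread.

\begin{de}\label{normalizer}
A \textit{normalizer} is a family of maps $\rho:Z(F)\to Z(F)$, one for each frame and not necessarily continuous, such that:
\begin{enumerate}
\item $\rho(j^*p)=j^*\rho(p)$ for every map $j$ of frames;
\item $\rho(p)=p$ if $F$ has no cuts;
\item $p$ and $\rho(p)$ have the same elements below each cut;
\item $\rho(p)$ is spread.
\end{enumerate}
\end{de}

\begin{lem}\label{normalization}
There is a normalizer $\rho$ with $\rho\circ\rho=\rho$.
\end{lem}
\begin{proof}
We first treat one partition $f$ and one finite set $a\subseteq\omega_1$. Let $\delta_1<\dots<\delta_m$ list $a\cap C_f$. These ordinals divide $a$ into consecutive blocks $\bar a_0,\dots,\bar a_m$, where $\bar a_l$ begins with $\delta_l$ for $l\geq1$. Let $F_{f,a}$ be the frame with a point for each element of $a$ and with cuts $d_1,\dots,d_m$.

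\begin{claim*}[\textbf{A}]
There is a spread $w_{f,a}\in Z(F_{f,a})$ such that:
\begin{itemize}
\item the elements below $d_l$ are the points of $\bar a_0,\dots,\bar a_{l-1}$ and the cuts $d_1,\dots,d_{l-1}$;
\item for $w_{f,a}$-almost all assignments, the restriction to the points respects $f$.
\end{itemize}
\end{claim*}

Let $\theta_m(\bar y_0,\dots,\bar y_m)$ be the first order formula over $\Omega_f$ saying that the map $\bar a_0\dots\bar a_m\mapsto\bar y_0\dots\bar y_m$ respects $f$. Going downwards, put
\[
\theta_{l-1}:=\forall z\,\exists\bar y_l\,(z\leq\min\bar y_l\wedge\theta_l).
\]
Then $\theta_l(\bar a_0,\dots,\bar a_l)$ holds for every $l$. Indeed, it holds for $l=m$. If it holds for some $l\geq1$, then no $z<\delta_l$ is a counterexample to $\theta_{l-1}(\bar a_0,\dots,\bar a_{l-1})$. The parameters lie below $\delta_l\in C_f$, so there is no counterexample at all.

Put $\bar b_0:=\bar a_0$. For arbitrary $\gamma_1,\dots,\gamma_m<\omega_1$, we can now choose tuples $\bar b_l=\bar b_l(\gamma_1,\dots,\gamma_l)$ successively, so that $\gamma_l\leq\min\bar b_l$ and $\theta_l(\bar b_0,\dots,\bar b_l)$ holds. Let $w_{f,a}$ be the image of the $m$-fold product $\VV\otimes\dots\otimes\VV$ under the map that sends $(\gamma_1,\dots,\gamma_m)$ to the assignment
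\[
d_l\mapsto\gamma_l,\qquad\bar a_l\mapsto\bar b_l.
\]
The values of the blocks and cuts with index less than $l$ depend only on $\gamma_1,\dots,\gamma_{l-1}$. As $\VV$ contains all final segments, these values are almost always less than $\gamma_l$. The remaining values are almost always at least $\gamma_l$. So the elements below $d_l$ are as stated, and the same dependence shows that $w_{f,a}$ is spread. Each cut has distribution $\VV$, so $w_{f,a}\in Z(F_{f,a})$. Finally, $\theta_m$ holds of every assignment used. This proves Claim (A).

\begin{claim*}[\textbf{B}]
There is a normalizer.
\end{claim*}

An admissible triple $(f,x,a)$ for $F$ determines a map $\hat x:F\to F_{f,a}$. It sends a point $s$ to the point $x(s)$, and a cut $d$ to the cut $d_l$ for which $\delta_l=x(d)$. Define
\[
\rho(p):=\Lim_p\hat x^*w_{f,a}.
\]
Clause (1) of Definition \ref{normalizer} follows from \eqref{change} and the continuity of pull-backs. Clause (2) is Lemma \ref{refinement}. In $\hat x^*w_{f,a}$, an element $s$ is below a cut $d$ exactly when $x(s)<x(d)$, and this gives (3). Clause (4) holds because the spread ultrafilters form a closed set. This proves Claim (B).

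To finish, fix a countable set of frames containing a copy of each frame. By clause (1), a normalizer is determined by its values on these. All four clauses are closed conditions in the topology of pointwise convergence. Thus the normalizers form a nonempty closed subset of the compact space $\prod_FZ(F)^{Z(F)}$. They are closed under composition, and $\rho\mapsto\rho\circ\rho'$ is continuous for each $\rho'$. Fact \ref{ellis} gives an idempotent.
\end{proof}

\begin{thm}[Existence of cut systems]\label{cutsexist}
There is a cut system over $S_{T_\Omega}$.
\end{thm}
\begin{proof}
Let $\rho$ be an idempotent normalizer, and put
\[
X(F):=\rho[Z(F)]=\{p\in Z(F):\rho(p)=p\}.
\]
This family is closed under pull-backs, and agrees with $S_{T_\Omega}$ on frames without cuts. If a pull-back of $p\in Z(F)$ already lies in $X$, then $\rho(p)$ has the same pull-back. Also, $\rho$ does not change what lies below a cut. For each existence assertion in the axioms, it is therefore enough to find a witness in $Z$ and apply $\rho$.

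(X1) For $A\in p$ and $B\in q$, consider the set
\[
\{(x,\eta):x\in A\text{ and }(x\circ j,\eta)\in B\}.
\]
It is nonempty, since the projection of $B$ to $\omega_1^E$ belongs to $j^*p$. These sets are closed under finite intersections, and any ultrafilter containing them is a witness.

(X2) The ultrafilter $p\otimes\VV$ is a witness in $Z$. Any witness in $X$ is spread, and so equals $p\otimes\VV$.

(X3) Let $b$ be small over $A$, and choose $h$ with $x(b)<h(x\rest A)$ for almost all $x$. For almost all $x$, the ordinal $x(d)$ exceeds the values of $x$ on $A$ and belongs to the club of ordinals closed under $h$. Hence $x(b)<x(d)$.

(X4) Let $B\in q$ and let $C$ be a club. For $x\in\omega_1^E$, let $h(x)$ be the least element of $C$ above all values of $x$. Since $q$ is large, some $(x,\eta)\in B$ has $h(x)\leq\eta$. So the sets
\[
\{(x,\eta,\delta):(x,\eta)\in B,\ \delta\in C,\ \ran(x)\subseteq\delta\leq\eta\}
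\]
are nonempty. They are closed under finite intersections, and any ultrafilter containing them is a witness.

(X5) Put $D(p,d):=\rho(D_0(p,d))$. Clauses (a) and (b) follow from Lemma \ref{duplication} and the first paragraph. Clause (c) follows from the same lemma, since $\rho$ commutes with pull-backs.
\end{proof}

\section{Homogeneous models}\label{secthom}

We now turn a cut system into a model. Call an $S$-model \textit{homogeneous} if, whenever two tuples have the same label, some automorphism maps the first to the second.

\subsection{Homogeneity Theorem}

\begin{thm}[Homogeneity]\label{homogeneous}
If there is a countable cut system over $S$, then there is a homogeneous full $S$-model of size $\leq\aleph_1$.
\end{thm}
\begin{proof}
We first add such a model by forcing. The \textit{level} of an ordinal $\alpha$, or of a pair $(\alpha,m)$, is $\alpha$. A condition of the forcing $\HH$ is a quadruple $(F,p,I,(g_i)_{i\in I})$ with the following properties.
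\begin{enumerate}
\item[(H1)] $F$ is a frame whose cuts are nonzero countable ordinals and whose points belong to $\omega_1\times\omega$. The index set $I$ is a finite subset of $\omega_1\times\omega$. Each nonzero level of a member of $F$ or $I$ is a cut of $F$.
\item[(H2)] $p\in X(F)$, and $s\in F$ is below a cut $\beta\in F$ if and only if $\lev(s)<\beta$.
\item[(H3)] Each $g_i$ is a set of pairs of points of $F$. Let $E_i$ be the frame whose points are these pairs, and whose cuts are the pairs $(\beta,\beta)$ with $\beta$ a cut of $F$ and $\beta>\lev(i)$. The two projections $\pi_0,\pi_1:E_i\to F$ satisfy $\pi_0^*p=\pi_1^*p$.
\end{enumerate}
Thus $g_i$ approximates an automorphism that fixes the cuts above $\lev(i)$. A condition is strengthened by enlarging $F$, $I$ and the $g_i$, and extending $p$. There is a condition with $F=I=\emptyset$.

\begin{claim*}[\textbf{A}]
Any nonzero countable ordinal $\beta$ above all levels of a condition can be added to it as a cut. Any extension of $p$ in $X(F+y)$ gives a stronger condition, once $y$ is suitably named.
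\end{claim*}

To add $\beta$, extend $p$ by (X2). The two pull-backs to $E_i+(\beta,\beta)$ agree on $E_i$, and both have $E_i$ below the new cut. They are equal by the uniqueness in (X2).

To add $y$, let $\alpha$ be the largest cut that $y$ is not below, or $0$ if there is none. Name $y$ by an unused pair $(\alpha,m)$. Then (H2) holds by transitivity of the preorder, and (H3) is unaffected. This proves Claim (A).

\begin{claim*}[\textbf{B}]
$\HH$ has the countable chain condition.
\end{claim*}

The \textit{pattern} of a condition is obtained by replacing its nonzero levels, in increasing order, by $1,2,\dots$. As the cut system is countable, there are countably many patterns. By the $\Delta$-system lemma, any uncountable set of conditions contains two distinct conditions
\[
(F',p',I',(g'_i)_{i\in I'})\quad\text{and}\quad(F,p,I,(g_i)_{i\in I})
\]
with the same pattern, whose sets of cuts are $K\cup L'$ and $K\cup L$, where $K<L'<L$ elementwise. The set $L$ is nonempty because the conditions are distinct. Let $d:=\min L$.

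The elements of $F$ below $d$ are exactly those of $F\cap F'$. We may thus identify $F^d$ with $F\cup F'$, so that $s\mapsto s'$ is the bijection $F\to F'$ given by the common pattern. We check that the following is a common extension: the frame is $F\cup F'$, the type is $D(p,d)$, the index set is $I\cup I'$, and the relation with index $i$ is $g_i\cup g'_i$. A relation that is not defined is read here as empty.

Clause (H1) is clear, and $D(p,d)$ extends $p$ and $p'$ by (X5)(a). By (X5)(b), all of $F'$ is below $d$, whereas no element of $F\setminus F'$ is. Together with (H2) for the two given conditions, this proves (H2). For (H3) there are three cases.

\medskip
\noindent\textbf{Case 1:} $i\in I\cap I'$. Then $\lev(i)<d$, so $c:=(d,d)$ is a cut of $E_i$. Let $q:=\pi_0^*p=\pi_1^*p$. In particular, the two coordinates of any element of $E_i$ are on the same side of $d$. The relation $g_i'$ is the image of $g_i$ under $s\mapsto s'$. Hence the frame attached to $i$ in the proposed extension is $E_i^c$, with projections $\pi_0^+$ and $\pi_1^+$. By (X5)(c),
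\[
(\pi_0^+)^*D(p,d)=D(q,c)=(\pi_1^+)^*D(p,d).
\]

\medskip
\noindent\textbf{Case 2:} $i\in I\setminus I'$. Then $\lev(i)\in L$. No cut of $L'$ exceeds $\lev(i)$, so the frame attached to $i$ does not change.

\medskip
\noindent\textbf{Case 3:} $i\in I'\setminus I$. Then $\lev(i)\in L'$, and the frame attached to $i$ gains the cuts $(\beta,\beta)$ for $\beta\in L$. Add them in increasing order. In both pull-backs, each new cut lies above everything that precedes it, because $F'$ is below $d$. So the pull-backs remain equal, by the uniqueness in (X2).

\medskip
This proves Claim (B). In particular, $\HH$ preserves $\omega_1$. Let $G$ be generic, and let $H_0$ be the set of points occurring in its conditions. The conditions define a labelling of $H_0$.

\begin{claim*}[\textbf{C}]
The labelling is saturated, and the resulting $S$-model $H$ is full.
\end{claim*}

Saturation follows by density from (X1) and Claim (A). Suppose that $b$ is small over a finite set $A\subseteq H_0$, and let $\beta:=\lev(b)$. If $\beta$ were nonzero and greater than all levels in $A$, then $A$ would be below the cut $\beta$ while $b$ would not, contradicting (X3). Hence a small type over a tuple has only countably many realizations. It also follows that points which are declared equal have the same level.

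Now let $q\in S(E+y)$ be a large extension of the label of a tuple $a$ in some condition. Add a cut $\beta$ on top, as large as we like. By (X4), extend $q$ to $q^+\in X(E+y+d)$, with $E$ below $d$ and $y$ not below $d$. By (X2), $q^+\rest(E+d)$ is the type that the condition gives to $(a,\beta)$. Then (X1) and Claim (A) add a realization of $q$ of level $\beta$. By density, $q$ is realized over $a$ on uncountably many levels. This proves Claim (C).

\begin{claim*}[\textbf{D}]
$H$ is homogeneous.
\end{claim*}

Suppose that tuples $a,b:E\to F$ of points have the same label in some condition. Take a new index $i$ whose level is the largest cut of $F$, or $0$ if $F$ has no cuts. Put $g_i:=\{(a(s),b(s)):s\in E\}$. Then $E_i$ has no cuts, and (H3) holds.

Next, let $i$ be any index of a condition, and let $u\in F$ be a point. Extend $\pi_0$ to $E_i+y$ by $y\mapsto u$, and let $q$ be the pull-back of $p$ along this map. Then $q\rest E_i=\pi_1^*p$. By (X1) with $j=\pi_1$, and by Claim (A), we can add a point $v$ to $F$ and the pair $(u,v)$ to $g_i$. Symmetrically, we can put $u$ into the range of $g_i$.

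By density, for each index $i$ occurring in $G$, the union of the relations $g_i$ has domain and range $H_0$. It preserves labels by (H3), and so induces an automorphism of $H$. By density again, any two tuples with the same label are matched by one of these automorphisms. This proves Claim (D).

\medskip
It remains to remove the forcing. Since $S$ is countable, one sentence of $\LL_{\omega_1\omega}(Q_1)$, with a new $(2m+2)$-ary symbol $G_m$ for each $m<\omega$, can say the following.
\begin{itemize}
\item Every $m$-tuple satisfies some $p\in S(m)$.
\item Over a tuple satisfying $p\in S(m)$, every extension $q\in S(m+1)$ of $p$ is realized. It is realized uncountably often if and only if it is large.
\item If $\bar u$ and $\bar v$ satisfy the same $p\in S(m)$, then $G_m(\bar u,\bar v,\cdot,\cdot)$ is the graph of a $\sigma$-automorphism sending $\bar u$ to $\bar v$.
\end{itemize}
By Lemma \ref{truth}, an expansion of $H$ satisfies this sentence. By Fact \ref{keisler}(2), the sentence has a model of size $\leq\aleph_1$ in the ground model. Its $\sigma$-reduct, labelled by the actual types, is a homogeneous full $S$-model.
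\end{proof}

\subsection{Models with countably many orbits}

The following consequence is not needed below, but it can be stated without any of our terminology.

\begin{cor}\label{orbits}
Every consistent countable $\LQ$-theory has a model whose automorphism group has only countably many orbits on finite tuples.
\end{cor}
\begin{proof}
If the theory has a countable model, that model will do. Otherwise it has a model with universe $\omega_1$, which we expand to a structure $\Omega$ as in Section \ref{sectcuts}. Take the cut system of Theorem \ref{cutsexist}, and make it countable by a collapse. In the extension, a reduct of the model given by Theorem \ref{homogeneous} is as required. Using symbols $G_m$ as above, and countably many names for representatives of the orbits, we can express this in $\LL_{\omega_1\omega}(Q_1)$. Now apply Fact \ref{keisler}(2).
\end{proof}

\section{Weak Beth property of $\LQ$}\label{sectbeth}

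Throughout this section, $\tau$ is a countable signature, $R\notin\tau$ is an $n$-ary relation symbol, $T_0$ is an $\LQ$-theory in $\tau$, and $\Phi=\Phi(R)$ is an $\LQ$-theory in $\tau\cup\{R\}$. A \textit{solution} in a structure $M$ is a relation $P\subseteq M^n$ with $(M,P)\models\Phi$. We write $\Phi(\theta)$ for the result of substituting a formula $\theta(\bar x)$ for $R$. We consider two hypotheses.
\begin{enumerate}
\item[(U)] Every model of $T_0$ of size $\leq\aleph_1$ has at most one solution.
\item[(E)] Every model of $T_0$ of size $\leq\aleph_1$ has at least one solution.
\end{enumerate}

\begin{rmk}\label{unique}
By Fact \ref{keisler}(1), hypothesis (U) says that the theory
\[
T_0\cup\Phi(R)\cup\Phi(R')\cup\{\neg\forall\bar x(R(\bar x)\leftrightarrow R'(\bar x))\}
\]
is inconsistent. It thus implies uniqueness in models of all sizes, in all forcing extensions.
\end{rmk}

All type systems below are in signatures $\sigma\supseteq\tau$ with $R\notin\sigma$, and are systems for theories $T\supseteq T_0$.

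\begin{de}
A set $r\subseteq S(n)$ \textit{solves} a type system $S$ for $T$ if $T\models_r\phi$ for every $\phi\in\Phi$.
\end{de}

By Lemma \ref{truth}, if $S$ is countable and $N$ is a full $S$-model, then $r$ solves $S$ if and only if $r^N$ is a solution in $N$.

\subsection{From sets of types to formulas}

An arbitrary set of types need not be described by a formula. For a set that solves the system of \textit{all} types, uniqueness forces such a description.

\begin{lem}[Descent Lemma]\label{descent}
Assume \textup{(U)}. Let $T\supseteq T_0$ be a complete consistent theory in a signature $\sigma$ of any size, let $S:=S_T$, and let $\lambda:=2^{|\sigma|+\aleph_0}$. Suppose that $\Col(\omega,\lambda)$ forces that some set solves the ground model system $S$. Then $\Phi(\theta)\subseteq T$ for some $\sigma$-formula $\theta$.
\end{lem}
\begin{proof}
In the collapse extension, $S$ is countable. Let $r$ solve it there. By Lemma \ref{generic}, a further extension contains a full $S$-model $N$. If $r'$ also solves $S$, then $r^N=(r')^N$ by Remark \ref{unique}. Since $N$ realizes all types in $S$, we get $r=r'$.

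So $r$ is a subset of the ground model that is definable in the collapse extension from ground model parameters. By weak homogeneity, $r$ belongs to the ground model, where we now work.

For $p\in S(E)$, put $p^r:=\{\psi:p\models_r\psi\}$. By Lemma \ref{truth}, this is the actual type of a tuple in $(N,r^N)$. Since consistency is absolute, $p^r$ is a type in the signature $\sigma\cup\{R\}$. It contains $p$ and the complete theory $T':=T^r\supseteq\Phi$.

\begin{claim*}
The set $r$ is clopen in the Stone space $S(n)$.
\end{claim*}

Otherwise some $p\in S(n)$ lies in the closures of both $r$ and its complement. Suppose that $p\notin r$. The other case is the same, with $\neg R$ in place of $R$. Each formula in $p$ belongs to some $q\in r$, and $q^r$ contains $T'\cup\{R(\bar x)\}$. Hence
\begin{equation}\label{bad}
T'\cup p\cup\{R(\bar x)\}
\end{equation}
is consistent.

Let $S':=S_{T'}$. In some forcing extension, both $S$ and $S'$ are countable and there is a full $S'$-model $N'$. Let $M$ be its $\sigma$-reduct, with each label restricted to $\sigma$. We check that $M$ is a full $S$-model.

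Let $a$ be a tuple with label $p'\in S'(E)$, and let $q\in S(E+y)$ extend the restriction of $p'$ to $\sigma$. By Lemma \ref{basic}(3), applied in the ground model, some $q'\in S'(E+y)$ contains $p'\cup q$, and $q'$ can be taken large if $q$ is large. Thus $q$ is realized over $a$, and uncountably often if it is large. If $q$ is small, it has countably many realizations, because the labels of $N'$ are actual types.

It follows that $r^M$ is a solution in $M$. So is $R^{N'}$, since $N'\models T'$. Some tuple of $N'$ has a label containing \eqref{bad}. That tuple belongs to $R^{N'}$ and not to $r^M$, contrary to Remark \ref{unique}. This proves the claim.

By the claim, $r=\{p:\theta\in p\}$ for some $\sigma$-formula $\theta$. Then $\theta$ defines $r^N$ in $N$, so $N\models\Phi(\theta)$. As $T$ is the theory of $N$, we have $\Phi(\theta)\subseteq T$.
\end{proof}

\subsection{Persistence of solutions}

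We now show that forcing cannot create a structure without a solution. This is where the homogeneous models are used.

\begin{thm}[Persistence]\label{persistence}
If \textup{(U)} and \textup{(E)} hold, then they hold in every forcing extension.
\end{thm}
\begin{proof}
For (U), see Remark \ref{unique}. Consider the statement
\[
\textit{Every type system with a countable cut system is solved by some set.}\tag{$\dagger$}
\]
It holds in the ground model. Indeed, given such a system $S$, let $H$ be the model from Theorem \ref{homogeneous}. By (E) and (U), it has a unique solution. Being unique, the solution is invariant under automorphisms. By homogeneity it is $r^H$ for some $r\subseteq S(n)$, and this $r$ solves $S$.

A countable type system together with a countable cut system can be coded by a real. The requirements of Definitions \ref{typesystem} and \ref{cutsystem} are Borel conditions on the code, since they quantify only over countable sets and consistency is given by a finitary calculus. By induction on formulas, ``$r$ solves $S$'' is Borel as well. So $(\dagger)$ is $\Pi^1_2$ in a code for $\tau$, $T_0$ and $\Phi$. By Fact \ref{shoenfield}, it holds in every forcing extension.

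Let $W$ be a forcing extension, and in $W$ let $M$ be a model of $T_0$ of size $\leq\aleph_1$.

\medskip
\noindent\textbf{Case 1:} $M$ is countable. The statement that every countable model of $T_0$ has a solution is $\Pi^1_2$, since in a countable structure each formula $Qy\,\psi$ is false. By Fact \ref{shoenfield}, it holds in $W$.

\medskip
\noindent\textbf{Case 2:} $M$ has size $\aleph_1$. Work in $W$, and assume that the universe of $M$ is $\omega_1$. Expand $M$ to a structure $\Omega$ in which all relations are named. By Theorem \ref{cutsexist}, there is a cut system over $S:=S_{T_\Omega}$. Each of its sets $X(F)$ consists of ultrafilters on $\omega_1^F$, so the collapse in Lemma \ref{descent} makes this cut system countable.

The collapse extension of $W$ is a forcing extension of the ground model, and so satisfies $(\dagger)$. Hence the collapse forces that some set solves $S$. By Lemma \ref{descent}, applied in $W$, there is a formula $\theta$ with $\Omega\models\Phi(\theta)$. The relation it defines is a solution in $M$.
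\end{proof}

\subsection{Definability Theorem}

The formula found in Case 2 may mention any relation on $\omega_1$. To obtain a formula in the signature $\tau$, we apply persistence to a generic model.

\begin{prop}\label{complete}
Assume \textup{(U)} and \textup{(E)}. For every complete consistent $\tau$-theory $T\supseteq T_0$, there is a $\tau$-formula $\theta$ with $\Phi(\theta)\subseteq T$.
\end{prop}
\begin{proof}
Let $S:=S_T$, and pass to any extension by $\Col(\omega,2^{\aleph_0})$. By Lemma \ref{descent}, it suffices to solve $S$ there. By Lemma \ref{generic} and Theorem \ref{persistence}, $\PP_S$ forces that $N_G$ has a unique solution. Let $\dot P$ be a name for it, and put
\[
r:=\{t(a):N\in\PP_S,\ a\in N^n,\ N\Vdash a\in\dot P\},
\]
where $t(a)$ is the label of $a$ in $N$.

Suppose that tuples $a$ in $N$ and $a'$ in $N'$ have the same label, while
\[
N\Vdash a\in\dot P\quad\text{and}\quad N'\Vdash a'\notin\dot P.
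\]
Both conditions are countable and saturated. By back-and-forth, there is a label-preserving bijection $h:N\to N'$ sending $a$ to $a'$. Extend $h$ to a permutation of $\omega_1$. It then acts as an automorphism of $\PP_S$ that maps $N$ to $N'$.

Let $G$ be generic with $N\in G$. Then $h[G]$ is generic, contains $N'$, and gives the same extension. The map $h$ is an isomorphism from $N_G$ onto $N_{h[G]}$, so it carries the unique solution of the former to the unique solution of the latter. But the first solution contains $a$ and the second omits $a'$, a contradiction.

It follows that $\PP_S$ forces $\dot P=r^{N_G}$. By Lemma \ref{truth}, $r$ solves $S$.
\end{proof}

\begin{thm}[Weak Beth Theorem for $\LQ$]\label{main}
Let $\tau$ be a countable signature, and let $T_0$ and $\Phi$ be $\LQ$-theories in $\tau$ and $\tau\cup\{R\}$, respectively. Suppose that every model of $T_0$ of size $\leq\aleph_1$ has exactly one expansion to a model of $\Phi$. Then there is an $\LQ$-formula $\theta(\bar x)$ in the signature $\tau$ such that
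\[
T_0\cup\Phi\models\forall\bar x\,(R(\bar x)\leftrightarrow\theta(\bar x)).
\]
In particular, $\LQ$ has the weak Beth property.
\end{thm}
\begin{proof}
By Remark \ref{unique}, there is a finite conjunction $\phi$ of members of $\Phi$ such that, in each model of $T_0$, at most one relation satisfies $\phi$. By Proposition \ref{complete}, the theory
\[
T_0\cup\{\neg\phi(\theta):\theta(\bar x)\text{ is a $\tau$-formula}\}
\]
has no consistent completion. Hence there are $\theta_1,\dots,\theta_m$ with $T_0\models\bigvee_{i}\phi(\theta_i)$. Put
\[
\theta:=\bigvee_{i}\Bigl(\theta_i\wedge\phi(\theta_i)\wedge\bigwedge_{l<i}\neg\phi(\theta_l)\Bigr).
\]
In every model of $T_0$, the relation defined by $\theta$ satisfies $\phi$. In a model of $T_0\cup\Phi$, so does $R$, and the two relations coincide.
\end{proof}

We collect some consequences.

\begin{cor}\leavevmode
\begin{enumerate}
\item $\LQ$ is a countably compact, axiomatizable logic that has the weak Beth property and fails the Beth property.
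\item For finite $\tau$, the set of $\LQ$-sentences $\phi(R)$ that have exactly one solution in every $\tau$-structure is computably enumerable, and is unchanged by forcing.
\end{enumerate}
\end{cor}
\begin{proof}
Item (1) combines Theorem \ref{main} with \cite{keisler} and \cite{friedman}. For (2), Theorem \ref{main} shows that $\phi$ is in the set if and only if Keisler's calculus proves both the uniqueness of $R$ and $\phi(\theta)$ for some $\tau$-formula $\theta$.
\end{proof}

\section*{Further work}

The explicit definition in Theorem \ref{main} comes from compactness, and the proof gives no bound on its length or its quantifier rank. It would be interesting to have a more direct argument that does.

It is also natural to try the method on stationary logic and on the Magidor--Malitz logics. Our proof does not apply to them as it stands. The Truth Lemma relies on the fact that a countable union is uncountable exactly when one of its members is, and the Magidor--Malitz quantifiers are not evaluated one type at a time in this way. Stationary logic can speak about the cuts themselves, whereas our construction keeps them outside the model and moves them freely during normalization.

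\end{document}
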